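\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\Sn}{S^{n-1}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\ee}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Lip}{{\mathrm{Lip}}}
\DeclareMathOperator{\dev}{dev}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}

\begin{document}

\title[Exponential convergence of symmetrizations]{Exponential convergence of Steiner and Schwarz symmetrizations in finitely many or random subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The speed at which successive Steiner or Schwarz symmetrals of a compact set in $\R^n$ approach a ball is studied in two settings, with no assumption of convexity. In the first, the subspaces come from a fixed finite set. Convergence is shown to be exponential, uniformly in the initial set and for every periodic ordering, if and only if an averaging operator on the sphere has a spectral gap. It follows that a periodic sequence of Schwarz symmetrizations that rounds every convex body does so exponentially fast. The same holds for Steiner symmetrizations in algebraic directions when $n\ge 3$, so that $n$ explicit directions suffice. For other directions a stretched exponential rate is obtained when $n\ge3$, while in the plane no finite set of directions gives an exponential rate. In the second setting the subspaces are random. A Steiner symmetrization in a uniformly distributed direction is shown to contract the expected excess moment of inertia by the factor $1-1/n$, which is best possible. This answers questions of Burchard and Fortier.
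\end{abstract}

\maketitle

\section{Introduction}

A set can be made as round as one likes by symmetrizing it repeatedly, and finitely many subspaces are enough for the purpose. Early examples are due to Tonelli \cite{Ton}, for Schwarz symmetrization in $\R^3$, and Eggleston \cite[p.~98]{Egg}, who cycled through Steiner symmetrizations in $n$ directions in $\R^n$. It is now well understood which finite sets of subspaces will do, but the proofs rest on compactness and do not say how long one has to wait. The study of rates for general symmetrization processes was proposed by Bianchi, Gardner, and Gronchi in the introduction to \cite{BGG2}. Here we carry it out for Steiner and Schwarz symmetrization.

Let $S_H$ denote symmetrization in a subspace $H$ of $\R^n$, of Steiner type if $\dim H=n-1$ and of Schwarz type if $1\le \dim H\le n-2$. Given a sequence $(L_m)$ of subspaces and a compact set $A$, write $A_m=S_{L_m}\cdots S_{L_1}A$. We call $(L_m)$ {\em exponentially universal} if there are $C,c>0$ such that
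\begin{equation}\label{expuniv}
\{x:\|x\|\le r-Ce^{-cm}\}\subset A_m\subset \{x:\|x\|\le r+Ce^{-cm}\}
\end{equation}
for all $m$ and all nonempty compact subsets $A$ of the unit ball, $r$ being the radius of a ball with the same volume as $A$. A finite set $\cF=\{H_1,\dots,H_k\}$ of subspaces is {\em generating} if no nonempty closed proper subset of $\Sn$ is rotationally symmetric with respect to every $H_j$. (For a hyperplane this means mirror symmetric. Section~\ref{prelim} has the definitions.)

Suppose that the members of $\cF$ have the same dimension and that $(L_m)$ is drawn from $\cF$, each member being used infinitely often. By a theorem of Klain \cite{Klain} and its extensions in \cite{BBGV,BGG2}, the symmetrals of every compact set converge to a centered ball exactly when $\cF$ is generating. For subspaces of dimension at most $n-2$, Bianchi, Gardner, and Gronchi \cite[Theorem~4.1]{BGG3} proved that $\cF$ is generating if and only if (a) the subspaces $H_j^\perp$ span $\R^n$ and (b) they do not split into two nonempty classes orthogonal to each other. For hyperplanes one must also require that the reflections generate an infinite group; see Eaton and Perlman \cite{EP} and Burchard, Chambers, and Dranovski \cite{BCD}. We know of no published rate of convergence for sequences drawn from a finite set.

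More is known when all directions are available. Klartag \cite{Kla} showed that $O(n^4\log^2(1/\ee))$ suitably chosen Steiner symmetrizations bring a convex body within a factor $1\pm\ee$ of a ball, and Coupier and Davydov \cite{CD} obtained the corresponding rate $e^{-c\sqrt m}$ for convex bodies and random directions. For compact sets and uniformly random directions, Burchard and Fortier \cite{BF} proved that the expected volume of the symmetric difference from the ball is $O(1/m)$, and Burchard and Chambers \cite{BC} that the expected Hausdorff distance between the boundaries is $O(m^{-1/(n+1)})$. Burchard and Fortier \cite[Section~3]{BF} ask whether the random sequence converges exponentially, how the rate depends on the dimension, and whether estimates like Klartag's hold without convexity. Recent qualitative results on general and random sequences may be found in \cite{KS,Uli}.

Our results for finite sets are as follows. Let $P_H$ be the operator that averages a function on $\Sn$ over the orthogonal maps fixing $H$ pointwise. We say that $\cF$ has a {\em spectral gap} if $(P_{H_1}+\cdots+P_{H_k})/k$ has norm less than 1 on the functions in $L^2(\Sn)$ with mean zero. The main result, Theorem~\ref{main}, states that this happens if and only if every periodic sequence that runs through $\cF$ is exponentially universal. In Theorem~\ref{dichotomy} we deduce that for Schwarz symmetrization, the qualitative conditions (a) and (b) already imply \eqref{expuniv} for all such sequences. For instance, if $n\ge 3$, alternating Schwarz symmetrizations about any two different axes through the origin round every compact set exponentially fast. The same theorem covers generating sets of hyperplanes with algebraic normal vectors when $n\ge 3$, and Corollary~\ref{explicit} shows that one may simply cycle through Steiner symmetrizations in the directions
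$$
e_1,\ \dots,\ e_{n-1},\ (1,\dots,1,2).
$$
The plane is different: by Corollary~\ref{plane}, no sequence drawn from a finite set of lines is exponentially universal. For non-algebraic hyperplanes and $n\ge3$ we do not decide whether the rate is always exponential, since by Theorem~\ref{main} this is a case of the open spectral gap problem for dense groups of rotations. However, Theorem~\ref{stretched} gives the rate $\exp(-cm^{1/25})$ for every generating set when $n\ge 3$.

All of this depends on a result about random subspaces, which we therefore prove first. Let $\cE(A)$ be the amount by which the moment of inertia of $A$ about the origin exceeds that of the centered ball of equal volume. Theorem~\ref{random} states that for a uniformly distributed hyperplane $H$,
$$
\EE\,\cE(S_HA)\le \left(1-\frac1n\right)\cE(A),
$$
with equality for all balls, and gives the sharp factor $1-2/n$ in codimension two. Corollary~\ref{randomcor} then yields exponential convergence of random Steiner and Schwarz symmetrals of compact sets, with an explicit dependence on $n$.

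Near the ball, $S_H$ behaves to first order like $P_H$, and this is why a spectral gap is necessary. (Minkowski symmetrization in a hyperplane acts on support functions exactly as $P_H$, a fact central to \cite{Kla}.) Sufficiency does not follow in the same way, because the error in the approximation depends on the regularity of the set. Our main tool is Lemma~\ref{transfer}, the gap transfer lemma, whose proof involves no linearization. It shows that if a round of symmetrizations barely lowers $\cE$, then all the sets in that round are close in a weighted symmetric difference. The spectral gap then forces the last of them to be almost invariant under $O(n)$, and Theorem~\ref{random} rules this out.

\section{Preliminaries}\label{prelim}

We work in $\R^n$, $n\ge 2$, with origin $o$, norm $\|\cdot\|$, and standard basis $e_1,\dots,e_n$. For $t\in\R$, let $B_t=\{x:\|x\|\le t\}$, which is empty if $t<0$, and let $B^n=B_1$. Volume is written $V$, or $V_q$ in a $q$-dimensional subspace, and $\kappa_q$ is the volume of the $q$-dimensional unit ball. The sphere $\Sn$, the Grassmannian $\cG(n,i)$, and closed subgroups of $O(n)$ carry their invariant probability measures. The symbols $+$, $\sd$, and $|H$ stand for Minkowski sum, symmetric difference, and orthogonal projection on $H$. Positive constants $C$ and $c$ may change from line to line.

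Subspaces in which we symmetrize are linear and have dimension between $1$ and $n-1$. If $H$ is one of them, $O(n)_H$ is the group of orthogonal maps that fix each point of $H$, and a set is {\em rotationally symmetric} with respect to $H$ if it is invariant under $O(n)_H$. We put $q=n-\dim H$ and write points as $x=y+z$, with $y\in H$ and $z\in H^\perp$. The {\em fiber} of a set $A$ over $y$ is $A(y)=\{z\in H^\perp:y+z\in A\}$. For compact $A$, the {\em symmetral} $S_HA$ is obtained by replacing each nonempty fiber by the closed ball in $H^\perp$ with center $o$ and the same $q$-dimensional volume.

We use the following standard facts. The map $S_H$ preserves compactness, volume, and inclusions, commutes with dilations, and satisfies $S_{\phi H}(\phi A)=\phi S_HA$ for $\phi\in O(n)$. For compact $A$ and $X$,
\begin{equation}\label{L1}
V(S_HA\sd S_HX)\le V(A\sd X).
\end{equation}
Hence $A_m=S_{L_m}\cdots S_{L_1}A$ depends continuously on $L_1,\dots,L_m$ in the symmetric difference metric. The Brunn-Minkowski inequality in $H^\perp$ gives $S_HA+S_HX\subset S_H(A+X)$, and in particular
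\begin{equation}\label{sums}
S_HA+X|H\subset S_H(A+X)\quad\text{and}\quad S_HA+B_t\subset S_H(A+B_t).
\end{equation}

Let $r(A)=(V(A)/\kappa_n)^{1/n}$ and $A^*=B_{r(A)}$. The {\em deviation} of $A$ is
$$
\dev A=\inf\{\ee>0: B_{r(A)-\ee}\subset A\subset B_{r(A)+\ee}\}.
$$
Thus $(L_m)$ is exponentially universal if $\dev A_m\le Ce^{-cm}$ for all $m$ and all nonempty compact $A\subset B^n$, with $C$ and $c$ independent of $A$. If this is required only of convex bodies $A\subset B^n$, we say that $(L_m)$ is {\em exponentially universal for convex bodies}. A sequence drawn from a finite set $\cF$ is {\em quasi-periodic} in $\cF$ if there is an $N$ such that any $N$ consecutive terms include every member of $\cF$.

The {\em moment of inertia} of $A$ is $I(A)=\int_A\|x\|^2\,dx$. It is a familiar means of tracking symmetrizations; see, for example, \cite{Vol}. The {\em excess} of $A$ is
\begin{equation}\label{excess}
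\cE(A)=I(A)-I(A^*)=\int_{A\sd A^*}\left|\|x\|^2-r(A)^2\right|dx,
\end{equation}
where the second equality holds because $V(A)=V(A^*)$. It is homogeneous of degree $n+2$, and $\cE(A)\le\kappa_n$ if $A\subset B^n$. For fixed $H$ we have $I(A)-I(S_HA)=\int_HJ_A(y)\,dy$, where
$$
J_A(y)=\int_{A(y)}\|z\|^2\,dz-\int_{(S_HA)(y)}\|z\|^2\,dz.
$$
Let $b\ge0$ and $Z=\{z\in H^\perp:\|z\|^2\le b\}$. Replacing both integrands by $\|z\|^2-b$ does not change $J_A(y)$, and the integral of $\|z\|^2-b$ over a set is least when the set is $Z$. Therefore
\begin{equation}\label{drop}
J_A(y)\le\int_{A(y)\sd Z}\left|\|z\|^2-b\right|dz,\quad\text{with equality if } V_q(Z)=V_q(A(y)).
\end{equation}
In particular, $J_A\ge0$ and $\cE(S_HA)\le\cE(A)$.

For a function $f$ on $\Sn$ or $\R^n$, let $P_Hf=\int_{O(n)_H}f\circ\phi\,d\phi$. In $L^2$, this is the orthogonal projection on the $O(n)_H$-invariant functions. On $\Sn$ it preserves each space of spherical harmonics and does not increase $\|f\|_\Lip$, the sum of $\|f\|_\infty$ and the Lipschitz constant of $f$. Let $\cP_l$ be the space of restrictions to $\Sn$ of polynomials of degree at most $l$. For $l\ge1$ and $f\in\cP_l$, the standard bound $\|f\|_\infty^2\le(\dim\cP_l)\|f\|_2^2$ and Bernstein's inequality on great circles give
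\begin{equation}\label{poly}
\|f\|_\infty\le Cl^{(n-1)/2}\|f\|_2\quad\text{and}\quad\|f\|_\Lip\le Cl^{(n+1)/2}\|f\|_2,
\end{equation}
where $C$ depends only on $n$.

Given $\cF=\{H_1,\dots,H_k\}$, let $T=(P_{H_1}+\cdots+P_{H_k})/k$. This operator is self-adjoint and positive semidefinite, and
$$
\langle f-Tf,f\rangle=\frac1k\sum_{j=1}^k\|f-P_{H_j}f\|_2^2.
$$
For $l\ge1$, define $\gamma_l\in[0,1]$ by letting $1-\gamma_l$ be the $L^2$ norm of $T$ on the functions in $\cP_l$ with mean zero. The numbers $\gamma_l$ decrease to a limit $\gamma(\cF)$, and $\cF$ has a spectral gap when $\gamma(\cF)>0$. Finally, let $Q_l$ be the orthogonal projection in $L^2(\R^n)$ that acts on each sphere with center $o$ as the projection on $\cP_l$. Then $Q_0f$ is the average of $f$ over $O(n)$, $Q_lf\to f$ as $l\to\infty$, and integration in polar coordinates shows that
\begin{equation}\label{gapRn}
\frac1k\sum_{j=1}^k\|f-P_{H_j}f\|_2^2\ge\gamma_l\left(\|f-Q_0f\|_2^2-\|f-Q_lf\|_2^2\right)
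\end{equation}
for $f\in L^2(\R^n)$.

\section{Exponential convergence via symmetrizations in random subspaces}\label{secrandom}

In this section we find the rate at which random symmetrizations reduce the excess. We begin with two lemmas, needed again later, that convert bounds on the excess into bounds on the deviation.

For $n$ consecutive Steiner symmetrizations in independent directions, the first lemma is due to Burchard and Chambers \cite[Theorem~2]{BC}, and we adapt their argument. The use of parallel sets in the second follows \cite{BC,BF}.

\begin{lem}\label{parallel}
Let $(L_m)$ be a sequence of subspaces with $L_1^\perp+\cdots+L_N^\perp=\R^n$. There is a constant $\Lambda$, depending only on $L_1,\dots,L_N$, such that the following hold whenever $A\subset B^n$ is compact and $0<t\le2$.

\noindent{\rm{(i)}} $V(A_m+B_t)\le V(A)+\Lambda t$ for $m\ge N$.

\noindent{\rm{(ii)}} There is a compact set $X$, possibly empty, with $X+B_t\subset A_N$ and $V(X)\ge V(A)-\Lambda t$.
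\end{lem}

\begin{proof}
Choose $\rho>0$ such that $B_\rho\subset\sum_{j=1}^N(B^n\cap L_j^\perp)$, and let $s=t/\rho$. Put $Z_0=\{o\}$, $Z_j=Z_{j-1}+(B_s\cap L_j^\perp)$, and $U_j=B_{js}\cap L_j^\perp$. Then $B_t\subset Z_N$, and since $Z_{j-1}\subset B_{(j-1)s}$,
\begin{equation}\label{Zj}
Z_j\subset Z_{j-1}|L_j+U_j.
\end{equation}
All the sets below lie in a ball depending only on $N$ and $\rho$. Hence increasing or decreasing by $js$ the radii of the fibers of a symmetral in $L_j$ (and discarding fibers whose radius becomes negative) changes its volume by at most $Ct$.

By \eqref{sums} and \eqref{Zj}, $A_j+Z_j\subset S_{L_j}(A_{j-1}+Z_{j-1})+U_j$, where $A_0=A$. Thus $V(A_j+Z_j)\le V(A_{j-1}+Z_{j-1})+Ct$, which gives (i) for $m=N$. By \eqref{sums}, $V(A_m+B_t)$ does not increase with $m$.

For (ii), let $W_0=A$ and $W_j=\{x:x+U_j\subset S_{L_j}W_{j-1}\}$. These sets are compact and $V(W_j)\ge V(W_{j-1})-Ct$. By \eqref{Zj} and \eqref{sums},
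$$
W_j+Z_j\subset S_{L_j}W_{j-1}+Z_{j-1}|L_j\subset S_{L_j}(W_{j-1}+Z_{j-1}).
$$
By induction $W_j+Z_j\subset A_j$, and we take $X=W_N$.
\end{proof}

\begin{lem}\label{convert}
In the setting of Lemma~\ref{parallel}, let $A$ be nonempty, let $m>N$, and write $\Sigma_m=S_{L_m}\cdots S_{L_{N+1}}$.

\noindent{\rm{(i)}} Let $Y=A_N+B_t$. If $\cE(\Sigma_mX)$ and $\cE(\Sigma_mY)$ are less than $\kappa_nt^{n+2}$, then
$$
\dev A_m\le 2t+\min\left\{\left(\frac{\Lambda t}{\kappa_n}\right)^{1/n},\ \frac{\Lambda t}{\kappa_nr(A)^{n-1}}\right\}.
$$

\noindent{\rm{(ii)}} If $\eta>0$ and $\cE(\Sigma_mZ)\le\eta$ for every compact $Z\subset B^n$, then $\dev A_m\le C\eta^{1/(n(n+2))}$, where $C$ depends only on $n$ and $\Lambda$.
\end{lem}

\begin{proof}
(i) By \eqref{sums}, $\Sigma_mX+B_t\subset A_m$ and $A_m+B_t\subset\Sigma_mY$. If $x\in A_m$ and $\|x\|>r(Y)+2t$, then $B_t+x\subset\Sigma_mY\setminus Y^*$. If $x\notin A_m$ and $\|x\|\le r(X)-2t$, then $B_t+x\subset X^*\setminus\Sigma_mX$. In either case the relevant integrand in \eqref{excess} is at least $t^2$ on $B_t+x$, contrary to the hypothesis. Hence $B_{r(X)-2t}\subset A_m\subset B_{r(Y)+2t}$. If $\rho$ is $r(X)$ or $r(Y)$, then $|\rho^n-r(A)^n|\le\Lambda t/\kappa_n$. The left-hand side is at least $|\rho-r(A)|^n$ and at least $|\rho-r(A)|\,r(A)^{n-1}$, and (i) follows.

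(ii) Let $t=4(\eta/\kappa_n)^{1/(n+2)}$. If $t>2$, it is enough to note that $\dev A_m\le1$. Otherwise $X,Y\subset B_3$, so both excesses in (i) are at most $3^{n+2}\eta<\kappa_nt^{n+2}$, and (i) applies.
\end{proof}

The next proof uses the following case of the Brascamp-Lieb-Luttinger inequality \cite[Theorem~3.4]{BLL}. If $f_1,\dots,f_p$ are nonnegative measurable functions on $\R^n$ whose positive superlevel sets have finite volume, and $a_j,b_j\in\R$, then
$$
\int_{\R^n}\int_{\R^n}\prod_{j=1}^pf_j(a_jx+b_jz)\,dx\,dz
$$
does not decrease when each $f_j$ is replaced by its symmetric decreasing rearrangement. The consequence \eqref{Phi} below is an instance of the rearrangement inequalities for $k$-plane transforms discussed by Christ \cite{Chr} and Baernstein and Loss \cite{BL}. What is new is its bearing on the rate of convergence.

\begin{thm}\label{random}
Let $1\le i\le n-1$ and let $\theta=\max\{i,n-2\}/n$. For every compact $A\subset\R^n$,
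\begin{equation}\label{sharp}
\int_{\cG(n,i)}\cE(S_HA)\,dH\le\theta\,\cE(A).
\end{equation}
If $i=n-1$ or $i=n-2$, equality holds for every ball, so $\theta$ cannot be reduced.
\end{thm}

\begin{proof}
Suppose first that $q=n-i$ is 1 or 2. A centered $q$-dimensional ball of volume $v$ has moment of inertia $c_qv^{1+2/q}$, where $c_1=1/12$ and $c_2=1/(2\pi)$. Hence
$$
I(S_HA)=\int_A\|x|H\|^2\,dx+c_q\int_HV_q(A(y))^{1+2/q}\,dy.
$$
Denoting the mean over $H$ of the last term by $\Phi(A)$, we obtain
\begin{equation}\label{meanI}
\int_{\cG(n,i)}I(S_HA)\,dH=\frac in\,I(A)+\Phi(A).
\end{equation}
If $q=1$ and $H=u^\perp$ with $u\in\Sn$, then
$$
\int_HV_1(A(y))^3\,dy=\int_{\R^n}\int_\R\int_\R1_A(x)1_A(x+su)1_A(x+tsu)\,|s|\,dt\,ds\,dx.
$$
Averaging over $u$ and putting $z=su$, we find that
$$
\Phi(A)=c\int_\R\int_{\R^n}\int_{\R^n}1_A(x)1_A(x+z)1_A(x+tz)\,\|z\|^{2-n}\,dx\,dz\,dt.
$$
If $q=2$, then $\int_HV_2(A(y))^2\,dy=\int_{\R^n}\int_{H^\perp}1_A(x)1_A(x+z)\,dz\,dx$, and so
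$$
\Phi(A)=c\int_{\R^n}\int_{\R^n}1_A(x)1_A(x+z)\,\|z\|^{2-n}\,dx\,dz.
$$
In each formula $c$ depends only on $n$. The factor $\|z\|^{2-n}$ equals 1 if $n=2$ and is its own rearrangement if $n\ge3$. The Brascamp-Lieb-Luttinger inequality therefore yields
\begin{equation}\label{Phi}
\Phi(A)\le\Phi(A^*).
\end{equation}
Since $S_HA^*=A^*$, \eqref{meanI} also gives $I(A^*)=(i/n)I(A^*)+\Phi(A^*)$. Subtracting this from \eqref{meanI} and using \eqref{Phi}, we get \eqref{sharp}. As $\Phi$ is translation invariant, equality holds for balls.

If $i<n-2$, choose $H'$ uniformly among the $(n-2)$-dimensional subspaces containing $H$. By Fubini's theorem, $A$ and $S_{H'}A$ have fibers of equal volume over each point of $H$, so $\cE(S_HA)=\cE(S_HS_{H'}A)\le\cE(S_{H'}A)$. Since $H'$ is uniformly distributed in $\cG(n,n-2)$ when $H$ is uniformly distributed in $\cG(n,i)$, the previous case applies.
\end{proof}

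\begin{rem}
{\em When $n=2$, equality holds in \eqref{sharp} for every convex body $K$, because Crofton's formula for the cubes of chord lengths gives $\Phi(K)=V(K)^2/(4\pi)$. Thus the expected excess of $K$ after $m$ independent uniformly random Steiner symmetrizations is exactly $2^{-m}\cE(K)$.}
\end{rem}

\begin{cor}\label{randomcor}
Let $L_1,L_2,\dots$ be independent and uniformly distributed in $\cG(n,i)$, and let $\theta\le1-1/n$ be as in Theorem~\ref{random}. If $A\subset B_R$ is compact and $V(A)=\kappa_n$, then
$$
\EE\,\cE(A_m)\le\theta^m\cE(A)\quad\text{and}\quad\EE\,\frac{V(A_m\sd B^n)}{\kappa_n}\le2\sqrt n\,R\,\theta^{m/2}.
$$
Moreover, $\limsup_{m\to\infty}(\dev A_m)^{1/m}\le\theta^{1/(n+2)}$ almost surely.
\end{cor}

\begin{proof}
The first inequality follows by iterating \eqref{sharp}. Let $V(A_m\sd B^n)=2\beta\kappa_n$, so that $V(B^n\setminus A_m)=\beta\kappa_n$. Among subsets of $B^n$ of this volume, the integral of $1-\|x\|^2$ is least for an outer shell. Hence
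$$
\cE(A_m)\ge\kappa_n\int_0^\beta\left(1-(1-s)^{2/n}\right)ds\ge\kappa_n\beta^2/n.
$$
The second inequality now follows from $\cE(A)\le\kappa_nR^2$ and Jensen's inequality.

For the last statement, rescale so that $A\subset B^n$. Almost surely $L_1^\perp+\cdots+L_n^\perp=\R^n$, and we condition on $L_1,\dots,L_n$. Let $\theta^{1/(n+2)}<\alpha<1$ and use Lemma~\ref{convert}(i) with $N=n$ and $t=\alpha^m$. By \eqref{sharp} and Markov's inequality, its hypothesis fails with probability at most $C(\theta/\alpha^{n+2})^m$. By the Borel-Cantelli lemma, almost surely $\dev A_m=O(\alpha^m)$.
\end{proof}

\section{Exponential convergence via symmetrizations in finitely many subspaces}\label{secfinite}

Our aim here is to show that a spectral gap is both sufficient and necessary for exponential convergence.

Let $w(x)=\left|\|x\|^2-1\right|$, and for compact sets $A$ and $W$ define
$$
d(A,W)=\int_{A\sd W}w(x)\,dx\quad\text{and}\quad D(A)=d(A,B^n).
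$$
By \eqref{excess}, $D(A)=\cE(A)$ if $V(A)=\kappa_n$. We associate with $A$ the nonnegative functions
$$
g_A=w\,1_{A\sd B^n}=(\|x\|^2-1)(1_A-1_{B^n})\quad\text{and}\quad f_A=\sqrt{g_A}.
$$
Then $\int g_A=D(A)$ and
\begin{equation}\label{metric}
\|g_A-g_W\|_1=\|f_A-f_W\|_2^2=d(A,W).
\end{equation}
The second expression for $g_A$ shows that for $y\in H$,
\begin{equation}\label{fibermass}
\int_{H^\perp}(g_A-g_{S_HA})(y+z)\,dz=J_A(y),
\end{equation}
so $D(A)-D(S_HA)=I(A)-I(S_HA)\ge0$. For $x\ne o$, let $\omega_H(x)=\|x|H^\perp\|/\|x\|$, the sine of the angle between $x$ and $H$.

The next lemma compares, in both directions, the drop in $D$ under $S_H$ with the distance from a symmetral. The weight $\omega_H$ in (ii) is needed because a small piece of $A$ lying outside $B^n$ and near $H$ may be displaced entirely at very little gain.

\begin{lem}\label{fiber}
There is a constant $C$, depending only on $n$, such that the following hold for all $H$, all compact $A$, and $0<\ee\le1/2$.

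\noindent{\rm{(i)}} If $W$ is compact and $S_HW=W$, then
$$
D(A)-D(S_HA)\le\frac2\ee\,d(A,W)+C\sqrt\ee\,D(W).
$$

\noindent{\rm{(ii)}} If $W=S_HA$, then
$$
\int_{\R^n}\omega_H|g_A-g_W|\le\frac2\ee\left(D(A)-D(W)\right)+C\sqrt\ee\,D(A).
$$
\end{lem}

\begin{proof}
In both parts $S_HW=W$. Fix $y\in H$ and write $s=\|z\|^2$ for $z\in H^\perp$. Up to a null set, $W(y)=\{s\le b\}$ for some $b\ge0$, while $B^n(y)=\{s\le a\}$ with $a=1-\|y\|^2$. On this fiber $w=|s-a|$. Put
$$
v=|s-b|,\qquad\lambda=|a-b|,\qquad D_y(X)=\int_{H^\perp}g_X(y+z)\,dz.
$$
We claim that
\begin{equation}\label{claim1}
\lambda\,V_q(\{w<\ee\lambda\})\le C\sqrt\ee\,D_y(W)
\end{equation}
and
\begin{equation}\label{claim2}
\int_{(A(y)\sd W(y))\cap\{v<\ee\lambda\}}\omega_Hw\,dz\le C\sqrt\ee\left(D_y(A)+D_y(W)\right).
\end{equation}

Assume this for the moment, and note that $|v-w|\le\lambda$. We have $v\le2w/\ee$ where $w\ge\ee\lambda$, and $v\le2\lambda$ elsewhere. Hence \eqref{drop} and \eqref{claim1} give
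$$
J_A(y)\le\int_{A(y)\sd W(y)}v\,dz\le\frac2\ee\int_{A(y)\sd W(y)}w\,dz+C\sqrt\ee\,D_y(W),
$$
and (i) follows by integration over $y$. In the same way, $w\le2v/\ee$ where $v\ge\ee\lambda$. If $W=S_HA$, then \eqref{claim2} and the case of equality in \eqref{drop} give
$$
\int_{A(y)\sd W(y)}\omega_Hw\,dz\le\frac2\ee J_A(y)+C\sqrt\ee\left(D_y(A)+D_y(W)\right).
$$
Integrating and using $D(W)\le D(A)$, we obtain (ii).

To prove the claim we may assume that $\lambda>0$. Observe that $w\le2\lambda$ where $v<\ee\lambda$. Also, if $0\le s_1<s_2$, the set $\{s_1\le s\le s_2\}$ has volume $\kappa_q(s_2^{q/2}-s_1^{q/2})$, so
\begin{equation}\label{shell}
c(s_2-s_1)s_2^{q/2-1}\le V_q(\{s_1\le s\le s_2\})\le C(s_2-s_1)s_2^{q/2-1}.
\end{equation}

Suppose first that $a\ge-b$, and let $M=\max\{a,b\}$. Then $\lambda\le2M$. The numbers between $b$ and $(a+b)/2$ form an interval in $[0,\infty)$ of length $\lambda/2$, whose right endpoint lies in $[M/2,M]$. For $s$ inside this interval, $y+z\in W\sd B^n$ and $w\ge\lambda/2$. By \eqref{shell},
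\begin{equation}\label{Dy}
D_y(W)\ge c\lambda^2M^{q/2-1}.
\end{equation}
Let $p$ be $a$ or $b$. If the set of $s\ge0$ with $|s-p|<\ee\lambda$ is nonempty, it is an interval of length $h\le2\ee\lambda$ whose right endpoint $s_2=p+\ee\lambda$ satisfies $h\le s_2\le2M$. If $\lambda\le M/2$, then $s_2\ge p\ge M/2$. If $\lambda>M/2$, we use instead $h/\sqrt{s_2}\le\sqrt h\le\sqrt{2\ee\lambda}$. Either way, $h/\sqrt{s_2}\le C\sqrt\ee\,\lambda/\sqrt M$. Therefore, by \eqref{shell} and \eqref{Dy},
$$
\lambda\,V_q(\{|s-p|<\ee\lambda\})\le C\lambda\frac h{\sqrt{s_2}}M^{(q-1)/2}\le C\sqrt\ee\,D_y(W).
$$
Taking $p=a$ gives \eqref{claim1}, and taking $p=b$ gives \eqref{claim2}.

Now suppose that $a<-b$. Then $|a|>\lambda/2$, so on the whole fiber $w>\lambda/2$ and $\|x\|^2\ge1+|a|>\lambda/2$. Consequently the left-hand side of \eqref{claim1} is zero, $D_y(W)\ge c\lambda b^{q/2}$, and
$$
\omega_H^2=s/\|x\|^2\le2(b+\ee\lambda)/\lambda\quad\text{where } v<\ee\lambda.
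$$
If $b\le\ee\lambda$, then $\omega_H\le2\sqrt\ee$ there, and \eqref{claim2} holds because $w1_{A\sd W}\le g_A+g_W$. If $b>\ee\lambda$, then $\omega_H\le2\sqrt{b/\lambda}$ there, and by \eqref{shell} the integral in \eqref{claim2} is at most
$$
C\sqrt{b/\lambda}\cdot\lambda\cdot\ee\lambda b^{q/2-1}=C\ee\sqrt{\lambda/b}\ \lambda b^{q/2}\le C\sqrt\ee\,D_y(W).
$$
This establishes the claim in all cases.
\end{proof}

Part (i) and Theorem~\ref{random} together show that for a symmetral, the distance from being $O(n)$-invariant controls the distance from the ball.

\begin{lem}\label{nonradial}
There is a $c_0>0$, depending only on $n$, such that if $W$ is compact, $V(W)=\kappa_n$, and $S_HW=W$ for some $H$, then
$$
\|f_W-Q_0f_W\|_2^2\ge2c_0D(W).
$$
\end{lem}

\begin{proof}
For $\phi\in O(n)$, we have $D(S_H\phi W)=\cE(S_{\phi^{-1}H}W)$. By Theorem~\ref{random} and Lemma~\ref{fiber}(i) with $A=\phi W$,
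$$
\frac{D(W)}n\le\int_{O(n)}\left(D(\phi W)-D(S_H\phi W)\right)d\phi\le\frac2\ee\int_{O(n)}d(\phi W,W)\,d\phi+C\sqrt\ee\,D(W).
$$
By \eqref{metric}, the last integral equals $2\|f_W-Q_0f_W\|_2^2$. It remains to choose $\ee$ so that $C\sqrt\ee\le1/(2n)$.
\end{proof}

We state the next lemma in terms of the truncated gaps $\gamma_l$, so that it can also be used when $\gamma(\cF)$ is not known to be positive.

\begin{lem}\label{transfer} {\em (Gap transfer lemma.)}
For each $N\in\N$ there are $c_1,C_1>0$, depending only on $n$ and $N$, with the following property. Let $L_1,\dots,L_N$ be a list of all the members of $\cF$, with repetitions allowed. Let $A$ be compact with $V(A)=\kappa_n$, and let $f=f_{A_N}$. If $l\in\N$ satisfies
\begin{equation}\label{lcond}
l\gamma_l^2\ge C_1\quad\text{and}\quad\|f-Q_lf\|_2^2\le c_0D(A_N),
\end{equation}
then $D(A_N)\le(1-c_1\gamma_l^{12})D(A)$.
\end{lem}

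\begin{proof}
Constants in this proof depend only on $n$ and $N$. Write $D=D(A)$ and $g_m=g_{A_m}$ for $0\le m\le N$. Since we may take $c_1\le1/2$, we can assume that $D(A_N)\ge D/2>0$. Let $\tau\in(0,1]$ be any number such that $D-D(A_N)\le\tau^3D$. It is enough to prove that $\tau\ge c\gamma_l^4$.

Each step lowers $D(A_m)$ by at most $\tau^3D$, so Lemma~\ref{fiber}(ii) with $\ee=\tau^2/2$ gives
\begin{equation}\label{weighted}
\int\omega_{L_m}|g_{m-1}-g_m|\le C\tau D,\quad m=1,\dots,N.
\end{equation}
To remove the weight, we shall show that the mass of each $g_m$ is spread almost evenly over all directions, so that little of it lies near a subspace.

Let $\psi$ be a Lipschitz function on $\Sn$, extended to $\R^n\setminus\{o\}$ so as to be homogeneous of degree 0. The elementary inequality
\begin{equation}\label{unit}
\left\|\frac x{\|x\|}-\frac{x'}{\|x'\|}\right\|\le\frac{2\|x-x'\|}{\|x\|}
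\end{equation}
shows that $|\psi(x)-\psi(x|L_m)|\le2\|\psi\|_\Lip\,\omega_{L_m}(x)$ whenever $x|L_m\ne o$, and so almost everywhere. By \eqref{fibermass},
$$
\left|\int\psi(x|L_m)(g_{m-1}-g_m)(x)\,dx\right|=\left|\int_{L_m}\psi(y)J_{A_{m-1}}(y)\,dy\right|\le\|\psi\|_\infty\tau^3D.
$$
Combining these facts with \eqref{weighted} and adding over consecutive steps, we obtain
\begin{equation}\label{weak}
\left|\int\psi\,(g_m-g_{m'})\right|\le C\|\psi\|_\Lip\,\tau D,\quad0\le m,m'\le N.
\end{equation}
Each $H\in\cF$ equals some $L_{m'}$, and then $\int(\psi-P_H\psi)g_{m'}=0$, because $g_{m'}$ is $O(n)_H$-invariant. We apply \eqref{weak} to $\psi-P_H\psi$ and average over $H\in\cF$ to get $|\int(\psi-T\psi)g_m|\le C\|\psi\|_\Lip\,\tau D$. Since $T$ does not increase $\|\cdot\|_\Lip$, adding these bounds for $\psi,T\psi,\dots,T^{p-1}\psi$ yields
\begin{equation}\label{Tp}
\left|\int(\psi-T^p\psi)\,g_m\right|\le Cp\,\|\psi\|_\Lip\,\tau D,\quad p\in\N,\ 0\le m\le N.
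\end{equation}

Now let $H\in\cF$, let $h$ be an integer with $1\le h\le l/2$, and take $\psi=(1-\omega_H^2)^h$. On $\Sn$ this is the polynomial $\|u|H\|^{2h}$. It satisfies $0\le\psi\le1$ and $\|\psi\|_\Lip\le3\sqrt h$, and
\begin{equation}\label{partition}
1-\psi\le\min\{1,h\omega_H^2\}\le\sqrt h\,\omega_H.
\end{equation}
Its mean $\bar\psi$ is at most $Ch^{-1/2}$, since $\psi(u)\le(1-(u\cdot e)^2)^h$ for any unit vector $e\in H^\perp$. Let $p=\lceil n\gamma_l^{-1}\log(2h)\rceil$, so that $p\le C\sqrt h/\gamma_l$. By \eqref{poly},
$$
\|T^p\psi-\bar\psi\|_\infty\le Ch^{(n-1)/2}(1-\gamma_l)^p\le Ch^{-1/2}.
$$
Thus $T^p\psi\le Ch^{-1/2}$. As $\int g_m\le D$, \eqref{Tp} shows that
$$
\int\psi\,g_m\le C\eta D\quad\text{for }0\le m\le N,\quad\text{where }\eta=h^{-1/2}+h\tau/\gamma_l.
$$
Choosing $H=L_m$ and using \eqref{metric}, \eqref{partition}, and \eqref{weighted}, we conclude that
\begin{equation}\label{close}
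d(A_{m-1},A_m)\le\int\psi\,(g_{m-1}+g_m)+\sqrt h\int\omega_{L_m}|g_{m-1}-g_m|\le C\eta D.
\end{equation}

Since $P_{L_m}$ is an orthogonal projection whose range contains $f_{A_m}$, \eqref{metric} and \eqref{close} give
$$
\|f-P_{L_m}f\|_2^2\le\|f-f_{A_m}\|_2^2=d(A_N,A_m)\le C\eta D,\quad m=1,\dots,N.
$$
On the other hand, by \eqref{gapRn}, Lemma~\ref{nonradial} with $W=A_N$, and \eqref{lcond},
$$
\frac1k\sum_{j=1}^k\|f-P_{H_j}f\|_2^2\ge\gamma_lc_0D(A_N)\ge\gamma_lc_0D/2.
$$
Hence there is a $C_2\ge1$, depending only on $n$ and $N$, such that
$$
\gamma_l\le C_2\left(h^{-1/2}+h\tau/\gamma_l\right)\quad\text{for }1\le h\le l/2.
$$
Set $C_1=10C_2^2$ and $h=\lceil4C_2^2/\gamma_l^2\rceil$. Then $h\le5C_2^2/\gamma_l^2\le l/2$ and $C_2h^{-1/2}\le\gamma_l/2$. It follows that $\tau\ge\gamma_l^4/(10C_2^3)$, as required.
\end{proof}

The constant in the following theorem is independent of the size, position, and regularity of $A$.

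\begin{thm}\label{contraction}
Let $L_1,\dots,L_N$ be a list of all the members of $\cF$, with repetitions allowed. For every compact $A\subset\R^n$,
$$
\cE(S_{L_N}\cdots S_{L_1}A)\le\left(1-c_1\gamma(\cF)^{12}\right)\cE(A),
$$
where $c_1>0$ depends only on $n$ and $N$.
\end{thm}

\begin{proof}
We may assume that $\gamma(\cF)>0$, that $\cE(A_N)>0$, and, after a dilation, that $V(A)=\kappa_n$. Then \eqref{lcond} holds for all large $l$, and Lemma~\ref{transfer} gives the result, since $\gamma_l\ge\gamma(\cF)$.
\end{proof}

For the converse we linearize at the ball.

\begin{lem}\label{linear}
Let $\beta>0$ and let $(L_m)$ be a sequence of subspaces such that $\dev K_m\le Ce^{-\beta m}$ for all $m$ and all convex bodies $K\subset B^n$. Then every polynomial $f$ on $\Sn$ with mean zero satisfies
$$
\limsup_{m\to\infty}\|P_{L_m}\cdots P_{L_1}f\|_2^{1/m}\le e^{-\beta/16}.
$$
\end{lem}

\begin{proof}
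For small $t>0$ and a function $\psi$ on $\Sn$ with $\|\psi\|_\Lip\le1$, let
$$
K[\psi]=\{\rho u:u\in\Sn,\ \rho\ge0,\ \rho^2\le1+t\psi(u)\}.
$$
We first show that for every $H$,
\begin{equation}\label{lin}
V\left(S_HK[\psi]\sd K[P_H\psi]\right)=O(t^{5/4}),
\end{equation}
with a constant depending only on $n$. The symmetric difference lies in the shell $\{w\le t\}$. As before, let $a=1-\|y\|^2$ and $s=\|z\|^2$. In the part of the shell where $a\le\sqrt t$ we have $s\le2\sqrt t$, so this part has volume $O(t^{5/4})$.

Fix $y\in H$ with $a>\sqrt t$. For $\xi\in\Sn\cap H^\perp$, let $u_\xi=y+\sqrt a\,\xi\in\Sn$. The mean $\psi_y$ of $\psi(u_\xi)$ over $\xi$ is the common value of $P_H\psi$ at the points $u_\xi$. If $x=y+\sqrt s\,\xi$ is in the shell, then $\|x-u_\xi\|\le t/\sqrt a\le t^{3/4}$, so $|\psi(x/\|x\|)-\psi(u_\xi)|\le2t^{3/4}$ by \eqref{unit}. Therefore the fiber of $K[\psi]$ over $y$ lies between the two sets
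$$
\{\sqrt s\,\xi:\xi\in\Sn\cap H^\perp,\ 0\le s\le a+t\psi(u_\xi)\pm2t^{7/4}\}.
$$
By polar coordinates and Taylor's formula, each of these has volume
\begin{equation}\label{fibervol}
\kappa_qa^{q/2}\left(1+\frac{qt\psi_y}{2a}+O\left(\frac{t^{7/4}}a+\frac{t^2}{a^2}\right)\right)=\kappa_qa^{q/2}\left(1+\frac{qt\psi_y}{2a}\right)+O(t^{5/4}).
\end{equation}
So the fiber of $S_HK[\psi]$ is a centered ball with volume of the form \eqref{fibervol}. The same argument for $P_H\psi$ shows that the fiber of $K[P_H\psi]$ lies between two centered balls with volumes of this form. Integration over $y$ proves \eqref{lin}.

Normalize $f$ so that $\|f\|_\Lip\le1$, and let $\psi_m=P_{L_m}\cdots P_{L_1}f$. As $f$ is smooth, $K=K[f]$ is a convex body in $B_2$ for all sufficiently small $t$. By \eqref{lin}, \eqref{L1}, and induction, $V(K_m\sd K[\psi_m])\le Cmt^{5/4}$. By hypothesis, $V(K_m\sd K^*)\le Ce^{-\beta m}$. Now $K^*=K[\alpha]$ for a constant $\alpha\in[-1,1]$, and
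$$
V(K[\psi_m]\sd K[\alpha])\ge ct\|\psi_m-\alpha\|_1\ge ct\|\psi_m\|_1/2,
$$
because $\psi_m$ has mean zero. Consequently,
$$
\|\psi_m\|_2^2\le\|\psi_m\|_1\le C\left(mt^{1/4}+e^{-\beta m}/t\right).
$$
For large $m$ we may take $t=e^{-\beta m/2}$, which gives $\|\psi_m\|_2^2\le Cme^{-\beta m/8}$.
\end{proof}

\begin{thm}\label{main}
Let $\cF=\{H_1,\dots,H_k\}$, where $1\le\dim H_j\le n-1$ for each $j$. Each of the conditions below implies the others.

\noindent{\rm{(i)}} $\cF$ has a spectral gap.

\noindent{\rm{(ii)}} There is a $\theta<1$ such that $\cE(S_{H_k}\cdots S_{H_1}A)\le\theta\,\cE(A)$ for every compact set $A$.

\noindent{\rm{(iii)}} Every quasi-periodic sequence in $\cF$ is exponentially universal.

\noindent{\rm{(iv)}} The sequence obtained by repeating the block $H_1,\dots,H_k,H_k,\dots,H_1$ is exponentially universal for convex bodies.
\end{thm}

\begin{proof}
(i)$\Rightarrow$(ii) This is contained in Theorem~\ref{contraction}. Applying (ii) to $B^n+x$ with $x\in H_1\cap\cdots\cap H_k$ shows that $x=o$. Hence either (i) or (ii) implies that $H_1^\perp+\cdots+H_k^\perp=\R^n$.

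(i)$\Rightarrow$(iii) Suppose that any $N$ consecutive terms of $(L_m)$ include all of $\cF$. Theorem~\ref{contraction}, applied to successive blocks of length $N$, gives $\cE(S_{L_m}\cdots S_{L_{N+1}}Z)\le Ce^{-cm}$ for all compact $Z\subset B^n$. Now use Lemma~\ref{convert}(ii).

(ii)$\Rightarrow$(iv) and (iii)$\Rightarrow$(iv) The first is proved in the same way, with $N=2k$, and the second is trivial.

(iv)$\Rightarrow$(i) Let $U=P_{H_k}\cdots P_{H_1}$. The product of the projections in one block is $U^*U$, which is self-adjoint and preserves each space of spherical harmonics. By Lemma~\ref{linear}, there is a $\beta>0$ such that all its eigenvalues on harmonics of positive degree are at most $e^{-k\beta/8}$. Thus $\|Uf\|_2\le e^{-k\beta/16}\|f\|_2$ for all $f\in L^2(\Sn)$ with mean zero. Since $f-Uf=\sum_jP_{H_k}\cdots P_{H_{j+1}}(f-P_{H_j}f)$, we obtain
$$
(1-e^{-k\beta/16})\|f\|_2\le\|f-Uf\|_2\le\sum_{j=1}^k\|f-P_{H_j}f\|_2,
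$$
and so $\gamma(\cF)>0$.
\end{proof}

\begin{cor}\label{plane}
If $n=2$, no sequence drawn from a finite set of lines is exponentially universal, even for convex bodies.
\end{cor}

\begin{proof}
Let $\vartheta$ be the polar angle and let $H_j$ have polar angle $\alpha_j$. For $l\in\N$ and $\alpha\in\R$, the operator $P_{H_j}$ maps $\cos l(\vartheta-\alpha)$ to $\cos l(\alpha_j-\alpha)\cos l(\vartheta-\alpha_j)$. By Dirichlet's theorem, $l\ge1$ can be chosen so that all the $l\alpha_j$ are as close as we please to multiples of $\pi$. For any $\eta\in(0,1)$ we can therefore find $f=\cos l\vartheta$ such that $\|P_{L_m}\cdots P_{L_1}f\|_2\ge(1-\eta)^m\|f\|_2$ for all $m$. The result follows from Lemma~\ref{linear}.
\end{proof}

\section{Rates of convergence from full rotational symmetry}\label{secgen}

We now pass from the qualitative assumption that $\cF$ is generating to rates of convergence. Three published results are needed.

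The first is the theorem of Eaton and Perlman \cite{EP}: an infinite irreducible subgroup of $O(n)$ generated by reflections in hyperplanes is dense in $O(n)$. Let $\Gamma$ be the group generated by the groups $O(n)_{H_j}$, each of which is generated by such reflections. If $\cF$ is generating, the orbits of $\Gamma$ are dense in $\Sn$, so $\Gamma$ is infinite and irreducible, and hence dense in $O(n)$.

The second is the spectral gap theorem of Bourgain and Gamburd \cite{BoG}; see Benoist and de Saxc\'e \cite{BdS} for all compact simple Lie groups. If $\phi_1,\dots,\phi_p\in SO(3)$ have algebraic entries and generate a dense subgroup, there is a $C$ such that
\begin{equation}\label{BG}
\|F\|^2\le C\sum_{j=1}^p\|\pi(\phi_j)F-F\|^2
\end{equation}
for all $F\in L^2(SO(3))$ with mean zero, where $\pi$ is the regular representation. By the Peter-Weyl theorem, \eqref{BG} then holds in every continuous unitary representation of $SO(3)$ with no nonzero invariant vector.

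The third is due to Varj\'u \cite[Theorem~6 and Corollary~7]{Var}. Let $G$ be a compact Lie group with semisimple identity component. Let $\mu$ be a probability measure on $G$, invariant under inversion, such that the support of $\mu*\mu$ generates a dense subgroup. Then there is a $c>0$ such that each Lipschitz function $F$ on $G$ with mean zero and $\|F\|_2=1$ satisfies
\begin{equation}\label{Varju}
\left\|\int_GF(\phi^{-1}\,\cdot\,)\,d\mu(\phi)\right\|_2\le1-\frac c{\log^2(\|F\|_\Lip+2)}.
\end{equation}

The proof of the next lemma uses bounded generation, a device well known in the study of Kazhdan's property (T); see \cite{Sha}.

\begin{lem}\label{gap}
Let $n\ge3$ and let $\cF$ be generating. Suppose that either some member of $\cF$ has dimension at most $n-2$, or all its members are hyperplanes having normal vectors with algebraic coordinates. Then $\cF$ has a spectral gap.
\end{lem}

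\begin{proof}
Call a set $X\subset O(n)$ {\em controlled} if there is a $C$ such that
$$
\|f\circ\phi-f\|_2\le C\max_j\|f-P_{H_j}f\|_2\quad\text{for all }\phi\in X\text{ and }f\in L^2(\Sn).
$$
Each $O(n)_{H_j}$ is controlled, with $C=2$. By the triangle inequality, so is any finite product of controlled sets, and hence any finite subset of $\Gamma$. It suffices to show that $SO(n)$ is controlled, for averaging over $\phi\in SO(n)$ then gives $\|f\|_2\le C\max_j\|f-P_{H_j}f\|_2$ when $f$ has mean zero.

We claim that for some two-dimensional subspace, the group of rotations in it, fixing its orthogonal complement, is controlled. This is clear if $\dim H_j\le n-2$ for some $j$. Otherwise all elements of $\Gamma$ have algebraic entries. The orbit under $\Gamma$ of a unit normal to $H_1$ is dense in $\Sn$, so it contains linearly independent vectors $v_1,v_2,v_3$ whose mutual angles are less than $\pi/5$. They have algebraic coordinates, and the reflections $R_j$ in $v_j^\perp$ belong to $\Gamma$. Let $E$ be the span of the $v_j$. The group generated by $R_1,R_2,R_3$ fixes $E^\perp$ and acts irreducibly on $E$, since no two of the $v_j$ are orthogonal. It is infinite, because the finite irreducible reflection groups in three dimensions are the symmetry groups of the regular polyhedra, whose mirrors meet at angles of at least $\pi/5$. By the Eaton-Perlman theorem it is dense in $O(E)$. Hence $\phi_1=R_1R_2$ and $\phi_2=R_2R_3$ generate a dense subgroup of $SO(E)$. Their entries are algebraic in the orthonormal basis of $E$ obtained from the $v_j$ by the Gram-Schmidt process. Let $\Pi f$ be the average of $f$ over $SO(E)$. By \eqref{BG} with $F=f-\Pi f$, for $\phi\in SO(E)$ we have
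$$
\|f\circ\phi-f\|_2\le2\|f-\Pi f\|_2\le C\max_{j=1,2}\|f\circ\phi_j-f\|_2.
$$
Thus $SO(E)$ is controlled, and the claim follows.

Write the controlled group of plane rotations as $\{\exp(tZ):t\in\R\}$, where $Z$ is skew-symmetric of rank two. Since $\Gamma$ is dense, the linear span of $\{\phi Z\phi^{-1}:\phi\in\Gamma\}$ contains every conjugate of $Z$ under $O(n)$, so it is the space of all skew-symmetric matrices. Choose a basis $Z_1,\dots,Z_p$ from this spanning set. Each group $\{\exp(tZ_j):t\in\R\}$ is controlled, and hence so is their product. By the inverse function theorem, this product contains a neighborhood of the identity in $SO(n)$. As $SO(n)$ is compact and connected, it is a finite power of that neighborhood, and is therefore controlled.
\end{proof}

\begin{thm}\label{dichotomy}
Let $n\ge3$ and let $\cF$ be a finite set of subspaces. Suppose that either some member of $\cF$ has dimension at most $n-2$, or all its members are hyperplanes having normal vectors with algebraic coordinates. For a quasi-periodic sequence $(L_m)$ in $\cF$, these three conditions are equivalent.

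\noindent{\rm{(i)}} $\cF$ is generating.

\noindent{\rm{(ii)}} $(L_m)$ is exponentially universal.

\noindent{\rm{(iii)}} $\dev K_m\to0$ for every convex body $K$.
\end{thm}

\begin{proof}
Lemma~\ref{gap} and Theorem~\ref{main} show that (i) implies (ii), and clearly (ii) implies (iii). If (i) fails, there is a nonempty closed proper subset $E$ of $\Sn$ invariant under each $O(n)_{H_j}$. The convex hull $K$ of $E\cup B_{1/2}$ has the same invariance, so $K_m=K$ for all $m$. Since $K\cap\Sn=E$, the body $K$ is not a centered ball, and (iii) fails.
\end{proof}

\begin{cor}\label{explicit}
Let $n\ge3$. Every quasi-periodic sequence in $\cF$ is exponentially universal in each of the following cases.

\noindent{\rm{(i)}} The members of $\cF$ have dimension at most $n-2$, and their orthogonal complements span $\R^n$ and do not split into two nonempty classes orthogonal to each other. This includes any two different lines and, for $1\le i\le n-2$, suitable sets of $\lceil n/(n-i)\rceil$ subspaces of dimension $i$.

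\noindent{\rm{(ii)}} $\cF$ consists of the $n$ hyperplanes orthogonal to $e_1,\dots,e_{n-1}$ and $(1,\dots,1,2)$.
\end{cor}

\begin{proof}
By Theorem~\ref{dichotomy}, we need only check that $\cF$ is generating. For (i), this is \cite[Theorem~4.1 and Corollaries~4.2 and~4.3]{BGG3}. In (ii), the vectors span $\R^n$ and the last is orthogonal to none of the others, so $\Gamma$ is irreducible. The angle $\alpha$ between $e_1$ and the last vector satisfies $2\cos2\alpha=4/(n+3)-2$. This is not an algebraic integer, so $\alpha/\pi$ is irrational and $\Gamma$ is infinite. By the Eaton-Perlman theorem, $\cF$ is generating.
\end{proof}

The numbers of subspaces in Corollary~\ref{explicit} cannot be lowered, since the orthogonal complements of the members of a generating set must span $\R^n$. Our last result requires no arithmetic assumption. We have not tried to optimize the exponent.

\begin{thm}\label{stretched}
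Let $n\ge3$, let $\cF$ be generating, and let $(L_m)$ be quasi-periodic in $\cF$. There are $C,c>0$ such that
$$
\dev A_m\le C\exp(-cm^{1/25})
$$
for all $m$ and all nonempty compact $A\subset B^n$.
\end{thm}

\begin{proof}
Suppose that any $N$ consecutive terms include all of $\cF$. Constants may now depend on $\cF$ and $N$, but not on $A$. It is enough to prove that
\begin{equation}\label{Estretched}
\cE(A_m)\le C\exp(-cm^{1/25}),
\end{equation}
since this can then be applied to $(L_m)_{m>N}$ and combined with Lemma~\ref{convert}(ii).

Let $\mu$ be the average of the invariant probability measures on the groups $O(n)_{H_j}$. Since $\Gamma$ is dense and $n\ge3$, \eqref{Varju} holds with $G=O(n)$. We apply it to $F(\phi)=f(\phi e_1)$, where $f\in\cP_l$ has mean zero and $\|f\|_2=1$. The left-hand side is then $\|Tf\|_2$, so \eqref{poly} yields
\begin{equation}\label{polylog}
\gamma_l\ge c/\log^2l,\quad l\ge2.
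\end{equation}

Next we estimate the high frequencies of a symmetral. We may assume that $V(A)>0$. Let $R=1/r(A)\ge1$, let $m\ge N$, and put $W=RA_m\subset B_R$ and $f=f_W$. Let $p(u,u')$ be the multiple of $(1+u\cdot u')^l$ that is a probability density in $u'\in\Sn$ for each $u\in\Sn$. If $u'$ has this density, the distribution of $\zeta=\|u-u'\|\in[0,2]$ does not depend on $u$. In fact $\zeta^2/4$ has the beta distribution with parameters $(n-1)/2$ and $l+(n-1)/2$, so $\EE\,\zeta^2=2(n-1)/(l+n-1)$. The function $\rho u\mapsto\int p(u,u')f(\rho u')\,du'$ is in the range of $Q_l$. By Jensen's inequality and the symmetry of $p$,
\begin{align*}
\|f-Q_lf\|_2^2&\le\int_{\R^n}\int_{\Sn}p(x/\|x\|,u')\,w(x)\left|1_W(x)-1_W(\|x\|u')\right|du'\,dx\\
&=2\int_{\R^n\setminus W}\int_{\Sn}p(x/\|x\|,u')\,w(x)\,1_W(\|x\|u')\,du'\,dx.
\end{align*}
If $\|x\|u'\in W$, then $\|x\|\le R$, so $w(x)\le R^2$ and $x\in W+B_{R\zeta}$, where $\zeta$ is the distance between $x/\|x\|$ and $u'$. By Fubini's theorem and Lemma~\ref{parallel}(i),
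$$
\|f-Q_lf\|_2^2\le2R^2\,\EE\,V\left((W+B_{R\zeta})\setminus W\right)\le2\Lambda R^{n+2}\,\EE\,\zeta\le CR^{n+2}l^{-1/2}.
$$

Let $E_j=\cE(A_{jN})\le\kappa_n$, and suppose that $j\ge1$ and $E_j>0$. Take $m=jN$ above, so that $D(W)=R^{n+2}E_j$, and let $l=\lceil(C_3/E_j)^2\rceil$. If the constant $C_3\ge e\kappa_n$ is large enough, the last estimate and \eqref{polylog} show that both conditions in \eqref{lcond} hold for the block of symmetrizations leading from $RA_{(j-1)N}$ to $W$. Put $x_j=\log(C_3/E_j)\ge1$. Then $\gamma_l\ge cx_j^{-2}$, and Lemma~\ref{transfer} gives
$$
x_j-x_{j-1}\ge cx_j^{-24}.
$$
The same holds for all smaller indices, and $1\le x_0\le\cdots\le x_j$. Adding these inequalities, we get $x_j\ge cjx_j^{-24}$, so $x_j\ge cj^{1/25}$. Since $\cE(A_m)$ does not increase with $m$, this proves \eqref{Estretched}.
\end{proof}

\section{Open problems}

\begin{prob}\label{probgap}
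If $n\ge3$, is every quasi-periodic sequence in a generating set of hyperplanes exponentially universal?
\end{prob}

By Theorem~\ref{main}, this asks whether every such set has a spectral gap. The proof of Lemma~\ref{gap} shows that the answer is positive in all dimensions $n\ge 3$ if \eqref{BG} holds for every pair of rotations generating a dense subgroup of $SO(3)$. The latter is a long-standing question; see \cite{PS,Var}.

\begin{prob}\label{probsharp}
For $1\le i\le n-3$, does \eqref{sharp} hold with $\theta=i/n$?
\end{prob}

Balls not centered at $o$ show that no smaller value is possible. Since \eqref{meanI} is valid for every $i$, the question is whether balls maximize the integral of $V_q(A\cap E)^{1+2/q}$ over all $q$-dimensional planes $E$, among compact sets $A$ of given volume, when $q\ge3$.

\begin{prob}\label{probfiber}
Is there an analogue of Theorem~\ref{main} for the fiber symmetrization studied in \cite{BGG2}, with the groups $O(n)_{H_j}$ replaced by the reflections in the $H_j$?
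\end{prob}

Finite sets of subspaces for which these reflections force full rotational symmetry are constructed in \cite[Section~3]{BGG3}. Fiber symmetrization in a subspace of codimension at least two need not preserve volume, so a substitute for the excess would have to be found.

\begin{thebibliography}{99}

\bibitem{BL} A.~Baernstein II and M.~Loss, Some conjectures about $L^p$ norms of $k$-plane transforms, {\em Rend. Sem. Mat. Fis. Milano} {\bf 67} (1997), 9--26.

\bibitem{BdS} Y.~Benoist and N.~de Saxc\'e, A spectral gap theorem in simple Lie groups, {\em Invent. Math.} {\bf 205} (2016), 337--361.

\bibitem{BBGV} G.~Bianchi, A.~Burchard, P.~Gronchi, and A.~Vol\v{c}i\v{c}, Convergence in shape of Steiner symmetrizations, {\em Indiana Univ. Math. J.} {\bf 61} (2012), 1695--1710.

\bibitem{BGG2} G.~Bianchi, R.~J.~Gardner, and P.~Gronchi, Convergence of symmetrization processes, arXiv:1908.03259.

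\bibitem{BGG3} G.~Bianchi, R.~J.~Gardner, and P.~Gronchi, Full rotational symmetry from reflections or rotational symmetries in finitely many subspaces, arXiv:2202.04004.

\bibitem{BoG} J.~Bourgain and A.~Gamburd, On the spectral gap for finitely-generated subgroups of $SU(2)$, {\em Invent. Math.} {\bf 171} (2008), 83--121.

\bibitem{BLL} H.~J.~Brascamp, E.~H.~Lieb, and J.~M.~Luttinger, A general rearrangement inequality for multiple integrals, {\em J. Funct. Anal.} {\bf 17} (1974), 227--237.

\bibitem{BC} A.~Burchard and G.~R.~Chambers, Perimeter under multiple Steiner symmetrizations, {\em J. Geom. Anal.} {\bf 25} (2015), 871--882.

\bibitem{BCD} A.~Burchard, G.~R.~Chambers, and A.~Dranovski, Ergodic properties of folding maps on spheres, {\em Discrete Contin. Dyn. Syst.} {\bf 37} (2017), 1183--1200.

\bibitem{BF} A.~Burchard and M.~Fortier, Random polarizations, {\em Adv. Math.} {\bf 234} (2013), 550--573.

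\bibitem{Chr} M.~Christ, Estimates for the $k$-plane transform, {\em Indiana Univ. Math. J.} {\bf 33} (1984), 891--910.

\bibitem{CD} D.~Coupier and Yu.~Davydov, Random symmetrizations of convex bodies, {\em Adv. in Appl. Probab.} {\bf 46} (2014), 603--621.

\bibitem{EP} M.~L.~Eaton and M.~D.~Perlman, Generating $O(n)$ with reflections, {\em Pacific J. Math.} {\bf 73} (1977), 73--80.

\bibitem{Egg} H.~G.~Eggleston, {\em Convexity}, Cambridge University Press, Cambridge, 1958.

\bibitem{KS} C.~Kipp and \'A.~Sagmeister, Random convergence of generalized Steiner processes, arXiv:2610.05113.

\bibitem{Klain} D.~A.~Klain, Steiner symmetrization using a finite set of directions, {\em Adv. in Appl. Math.} {\bf 48} (2012), 340--353.

\bibitem{Kla} B.~Klartag, Rate of convergence of geometric symmetrizations, {\em Geom. Funct. Anal.} {\bf 14} (2004), 1322--1338.

\bibitem{PS} O.~Pikhurko and K.~Sakamoto, A zero-one law for the spectral gap property of pairs in $SU(2)$, arXiv:2603.17869.

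\bibitem{Sha} Y.~Shalom, Bounded generation and Kazhdan's property (T), {\em Inst. Hautes \'Etudes Sci. Publ. Math.} {\bf 90} (1999), 145--168.

\bibitem{Ton} L.~Tonelli, Sulla propriet\`a di minimo della sfera, {\em Rend. Circ. Mat. Palermo} {\bf 39} (1915), 109--138.

\bibitem{Uli} J.~Ulivelli, Iterated Steiner symmetrization of convex bodies always converges in shape, arXiv:2611.21167.

\bibitem{Var} P.~P.~Varj\'u, Random walks in compact groups, {\em Doc. Math.} {\bf 18} (2013), 1137--1175.

\bibitem{Vol} A.~Vol\v{c}i\v{c}, Random symmetrizations of measurable sets, arXiv:0902.0462.

\end{thebibliography}

\end{document}
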